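\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Vect}{Vect}
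\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Good Reduction and Mixed Tate Motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a N\'eron--Ogg--Shafarevich criterion for mixed Tate motives. Let $F$ be any number field and $S$ any finite set of primes. A mixed Tate motive over $F$ is unramified outside $S$ if and only if, up to a twist, it is a direct summand of the cohomology of a pair $(X,B)$, where $X$ is smooth and projective over the ring of $S$-integers and $B$ is a relative normal crossing divisor. This is the converse of a criterion of Goncharov. We then construct such pairs, over a regular base ring, for all motives generated by smooth projective schemes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Mixed Tate Motives}
The abelian category $\MT(F)$ of mixed Tate motives over a number field $F$ was constructed by Levine \cite{Le1}. Its objects are iterated extensions of the motives $\Q(-n)$, of weight $2n$. Let $S$ be a finite set of primes of $F$, and let $\OO_{F,S}$ be the ring of $S$-integers. Deligne and Goncharov \cite{DG} defined the subcategory $\MT(\OO_{F,S})$ of motives \emph{unramified outside $S$}: one requires that every subquotient which is an extension of some $\Q(n)$ by $\Q(n+1)$ has its class in $\OO_{F,S}^{\times}\otimes\Q$. In this subcategory
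\begin{equation}\label{ext}
\Ext^1(\Q(0),\Q(n))=K_{2n-1}(\OO_{F,S})\otimes\Q,\qquad n\geq 1.
\end{equation}
A motive is unramified at a prime $v\nmid\ell$ if and only if its $\ell$-adic realization is unramified at $v$ \cite[Proposition 1.7]{DG}. Neither description says anything about the varieties from which the motive comes.

\subsection{Good Reduction}
Let $\OO$ be a regular noetherian domain of finite Krull dimension.

\begin{definition}
A good pair over $\OO$ consists of a smooth projective $\OO$-scheme $X$, not necessarily connected, and a divisor $B=B_1\cup\dots\cup B_k$ such that each $B_I=\bigcap_{i\in I}B_i$ is either empty or smooth over $\OO$ of codimension $|I|$. It is a Tate pair if the motives of $X$ and of all $B_I$ are direct sums of powers of the Lefschetz motive.
\end{definition}

The cohomology of a Tate pair over $\OO_{F,S}$ is unramified outside $S$. This is a case of Goncharov's criterion \cite[Section 3]{G2}, which Goncharov and Manin \cite{GM} used to prove that the multiple $\zeta$-motives are unramified over $\Z$. Our subject is the converse problem: \emph{does every unramified mixed Tate motive come from a pair with good reduction?}

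As far as we know, an answer has been available only where explicit generators of the category are known. Brown \cite{Br} proved that the fundamental group of $\PP^1-\{0,1,\infty\}$ generates $\MT(\Z)$. Deligne \cite{De} and Hirose \cite{Hi} obtained analogues for certain cyclotomic rings, and Goncharov \cite{G1} showed that the analogue fails at prime levels $p\geq 5$. For an arbitrary number field, Kupers, Rudenko and Sierra \cite{KRS} recently proved that all framed mixed Tate motives are combinations of multiple polylogarithms. Their theorem does not restrict the primes at which the underlying configurations of points degenerate. Indeed, four points of $\PP^1(F)$ can never stay distinct at a prime with residue field $\mathbb F_2$.

\subsection{Main results}
In section 2, we study arrangements of smooth subschemes with smooth intersections, and we turn them into good pairs by blowing up.

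In section 3, we prove the key proposition: \emph{after the arrangement is enlarged in a way that loses no cohomology, a motivic cohomology class becomes a combination of Chern characters of vector bundles}. Such a class extends to a product of Grassmannians. No general position argument is used, so the construction introduces no bad primes.

In section 4, we apply this to the successive extension classes of a mixed Tate motive and obtain:

\begin{theorem}\label{main}
Let $F$ be a number field, $S$ a finite set of primes, possibly empty, and $M$ an object of $\MT(\OO_{F,S})$ with weights in $[0,2n]$. Then there is a Tate pair $(X,B)$ over $\OO_{F,S}$ such that $M$ is a direct summand of
\[H^{2n}(X_F,B_F).\]
\end{theorem}

\begin{corollary}\label{nos}
For a mixed Tate motive $M$ over $F$ the following are equivalent:
\begin{enumerate}
\item for every $\ell$, the $\ell$-adic realization of $M$ is unramified at all primes $v\notin S$ not dividing $\ell$;
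\item a twist of $M$ is a direct summand of some $H^q(X_F,B_F)$, where $(X,B)$ is a Tate pair over $\OO_{F,S}$;
\item a twist of $M$ is a direct summand of some $H^q(X_F-B_F)$, where $(X,B)$ is a Tate pair over $\OO_{F,S}$.
\end{enumerate}
\end{corollary}

In section 5, we drop the Tate hypothesis. Let $\DM(\OO)$ be the category of motives over $\OO$ with rational coefficients. Let $C(X)$ and $C(X,B)$ denote the cohomological motives of a scheme and of a pair. We prove:

\begin{theorem}\label{smooth}
Let $\OO$ be a regular noetherian domain of finite Krull dimension. An object $M$ of $\DM(\OO)$ lies in the thick subcategory generated by the motives $C(P)(n)$, with $P$ smooth and projective over $\OO$ and $n\in\Z$, if and only if some $M(r)[s]$ is a direct summand of $C(X,B)$ for a single good pair $(X,B)$ over $\OO$.
\end{theorem}

The objects in Theorem \ref{smooth} are the analogues of Levine's smooth motives \cite{Le2}. Both theorems are existence statements, and we give no bound for the dimension of $X$.

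\begin{remark}
Several of our tools have close antecedents. Grayson and Walker \cite{GW} described $K$-theory by maps to Grassmannians, using homotopies parametrized by $\A^1$. Lemma \ref{gc} is a projective version of their argument. Homotopies parametrized by $\PP^1$ also play a central role in \cite{AHI}. The blowups of section 2 are those of wonderful compactifications \cite{Li}, and projective normal crossing varieties modelled on a given simplicial complex were constructed in \cite{KK}.
\end{remark}

\section{Arrangements and their motives}

All schemes are over $\OO$. We work in the stable $\infty$-category $\DM(\OO)$ of Beilinson motives \cite{CD}. Limits, colimits and fibres are meant in the homotopical sense. For $p:Y\to\Spec\OO$ put $C(Y)=p_*\Q$, and put $C(Z,Y)=\fib(C(Z)\to C(Y))$ for $Y\subset Z$. Write $\LL=\Q(-1)[-2]$. A smooth projective scheme is \emph{pure Tate} if its motive is a direct sum of powers of $\LL$. We use the following facts from \cite{CD,Deg}.

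\begin{enumerate}
\item[(a)] The functor $C$ is $\A^1$-invariant and satisfies descent for closed covers and abstract blowups.
\item[(b)] If $P$ is smooth and projective of relative dimension $d$, then $C(Y\times P)=C(Y)\otimes C(P)$, and the dual of $C(P)$ is $C(P)\otimes\LL^{-d}$. Gysin maps exist and satisfy the projection and excess intersection formulas. The usual formulas for projective bundles, Grassmannians and blowups hold.
\item[(c)] For regular schemes, the Chern character identifies the rational $K$-theory spectrum with the cohomology theory represented by $\bigoplus_n\Q(n)[2n]$, naturally and compatibly with products.
\end{enumerate}

\begin{definition}
An arrangement in a smooth projective scheme $Z$ is a finite set $\Y$ of nonempty closed subschemes, smooth over $\OO$, such that the scheme-theoretic intersection of two members is empty or is a member.
\end{definition}

We order $\Y$ by inclusion and put
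\[C(\Y)=\lim_{W\in\Y}C(W),\qquad \CH^n(\Y)=\Hom(\LL^n,C(\Y)).\]
If $Y$ is the union of the members, then $C(\Y)=C(Y)$. This follows from (a) by induction, removing a maximal member. Products of arrangements are defined memberwise. Since the limit is finite, (c) gives
\begin{equation}\label{chern}
\ch:\ \pi_0\Big(\lim_{W\in\Y}K(W)\Big)\otimes\Q\ \cong\ \bigoplus_n\CH^n(\Y).
\end{equation}

A \emph{vector bundle on $\Y$} is a family of bundles $\E_W$ with isomorphisms $\E_{W'}|_W\cong\E_W$ for $W\subset W'$, satisfying the cocycle condition. Its sections, and morphisms from $\Y$ to a scheme, are likewise compatible families. A bundle of constant rank which is generated by finitely many sections gives a morphism from $\Y$ to a Grassmannian.

We will make new arrangements as follows. Let $Z\subset\PP^a$, let $R$ and $G_0$ be smooth and projective, and let
\begin{equation}\label{graph}
f:\Y\times R\longrightarrow \PP^a\times G_0
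\end{equation}
be a morphism which is a closed immersion on each $W\times R$, and whose first component is the projection to $W\subset\PP^a$. The images of $W\times R$ and $W'\times R$ meet in a subscheme lying over $W\cap W'$, hence exactly in the image of $(W\cap W')\times R$. So the images form an arrangement with motive $C(\Y\times R)$.

\begin{proposition}\label{blowup}
Let $\Y$ be an arrangement in $Z$ whose union $Y$ is nowhere dense. Then $C(Z,Y)\cong C(X,B)$ for a good pair $(X,B)$. If $Z$ and the members of $\Y$ are pure Tate, then $(X,B)$ can be taken to be a Tate pair.
\end{proposition}

\begin{proof}
Replace the members by their connected components. The intersection of two members is now a disjoint union of members. For the induction we also carry a divisor $D$, initially empty, such that $(Z,D)$ is a good pair and every member is transversal to all the $D_I$.

Blow up a minimal member $W_0$. Every other member contains $W_0$ or is disjoint from it. Let $W,W'$ contain $W_0$. Since $W\cap W'$ is smooth and $W_0$ is transversal to the $D_I$, near a point of $W_0$ there are \'etale coordinates over $\OO$ in which $W_0,W,W'$ are coordinate subspaces and the branches of $D$ are cut out by coordinates along $W_0$. In the standard charts of the blowup one reads off the following. The exceptional divisor together with the inverse image of $D$ defines a good pair. The strict transforms of $W,W'$ are smooth and transversal to its strata. Their intersection is the strict transform of $W\cap W'$, the strict transform of $W_0$ being empty. Thus the hypotheses hold again, with one member fewer.

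At the end we have a good pair $(X,B)$ and a projective map $X\to Z$ which is an isomorphism over $Z-Y$, with $B$ the inverse image of $Y$. By (a), $C(X,B)=C(Z,Y)$.

In the Tate case, we claim that all the schemes $D_I$ and $W\cap D_I$, including $D_\emptyset=Z$, are pure Tate at every stage. Indeed, each new one is an old one, or the blowup of an old one along $W_0\cap D_I$, or a projective bundle over $W_0\cap D_I$.
\end{proof}

\begin{definition}
An object of $\DM(\OO)$ is realizable if it is a direct summand of $C(X,B)$ for a good pair. It is Tate realizable if the pair can be taken to be a Tate pair.
\end{definition}

Both classes are closed under direct sums and under tensoring with $\LL$. Our task is to show that they are closed under suitable fibres. The next lemma will be used to recognize a fibre as a direct summand.

\begin{lemma}\label{retract}
Let $\alpha:A\to M$ and $f:A'\to M'$ be morphisms in a triangulated category. Suppose there are morphisms $i:A\to A'$, $p:A'\to A$, $\iota:M\to M'$ and $r:M'\to M$ such that
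\[r\iota=1,\qquad fi=\iota\alpha,\qquad rf=\alpha p.\]
Then $\fib(\alpha)$ is a direct summand of $\fib(f)\oplus A$.
\end{lemma}

\begin{proof}
We have $\alpha pi=rfi=\alpha$. Hence the maps
\[(i,1):A\to A'\oplus A,\qquad (p,1-pi):A'\oplus A\to A,\]
together with $\iota$ and $r$, exhibit $\alpha$ as a retract of $(f,0):A'\oplus A\to M'$. Complete the two squares to morphisms of triangles. The composite $\fib(\alpha)\to\fib(f)\oplus A\to\fib(\alpha)$ is an isomorphism by the five lemma.
\end{proof}

To check the last condition of Lemma \ref{retract}, we need $M$ to be well placed with respect to cup products.

\begin{lemma}\label{normal}
Let $M_0$ be realizable, and let $M$ be $M_0\otimes\LL$ or $M_0[-1]$. There are an arrangement $\Y$ in some $Z$, a very ample bundle $\OO_Z(1)$ with first Chern class $h$, and morphisms $\iota:M\to C(\Y)$, $r:C(\Y)\to M$ with $r\iota=1$, such that:
\begin{enumerate}
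\item the product of $C(\Y)$ vanishes on $M\otimes M$;
\item the composite of the unit $\Q\to C(\Y)$ with $r$ is zero;
\item the composite of multiplication by $h$ with $r$ is zero.
\end{enumerate}
If $M_0$ is Tate realizable, the members of $\Y$ can be taken pure Tate.
\end{lemma}

\begin{proof}
Let $M_0$ be a summand of $C(X,B)$. The subscheme
\[(X\times\{0,\infty\})\cup(B\times\PP^1)\subset X\times\PP^1\]
is the union of an arrangement $\Y_0$. By (a) and the projective bundle formula, its motive is $C(X)\oplus C(X,B)\oplus(C(B)\otimes\LL)$. So $M_0$ is a summand of $C(\Y_0)$.

The object $\LL$ is a summand of $C(\PP^1)$. The object $\Q[-1]$ is a summand of the motive of the coordinate triangle in $\PP^2$, as one sees by restricting to the complement of the line $x_0+x_1+x_2=0$. In both cases the summand has square zero, and the projection to it kills the unit. Multiplying $\Y_0$ by $\PP^1$ or by the triangle, we obtain an arrangement $\Y_1$ with maps $\iota_1,r_1$ satisfying (1) and (2).

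Choose a very ample class $h_1$ on its ambient scheme, and choose $k$ with $h_1^{k+1}=0$. Put $\Y=\Y_1\times\PP^k$ and $h=h_1+t$, where $t$ is the hyperplane class of $\PP^k$. The morphism
\[C(\Y)=\bigoplus_{j=0}^kC(\Y_1)\,t^j\longrightarrow C(\Y_1),\qquad y\,t^j\mapsto y\,(-h_1)^j,\]
is a retraction of the pullback and kills the multiples of $h$. Let $r$ be its composite with $r_1$, and let $\iota$ be $\iota_1$ followed by the pullback.
\end{proof}

\section{Vector bundles on arrangements}

A class on the left of \eqref{chern} is a family of $K$-theory classes glued by higher homotopies, and it need not come from a vector bundle. We will realize these homotopies by adding new projective components to the arrangement.

\subsection{Projective simplices}
Put $T^p=(\PP^1)^p$, and write its points as $(t_0,t_1,\dots,t_{p+1})$ with $t_0=0$ and $t_{p+1}=1$. Repeating and omitting coordinates makes $T^\bullet$ a cosimplicial scheme. Equivalently, $T^p$ is the scheme of maps from the set $\Hom_\Delta([p],[1])$ to $\PP^1$ which send the two constant elements to $0$ and $1$. It contains the cosimplicial open subscheme $\A^\bullet$.

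For a presheaf of spaces $\Phi$ put
\[\Sing\Phi(V)=|\Phi(V\times T^\bullet)|.\]
This functor preserves finite products and colimits. A natural map $\Phi(V)\to\Phi'(V\times\PP^1)$ gives a simplicial homotopy between the two maps $\Sing\Phi\to\Sing\Phi'$ obtained at $0$ and at $1$. To see this, pull back along the coordinate $T^p\to\PP^1$ attached to each element of $\Hom_\Delta([p],[1])$.

Let $\Vect(V)$ be the groupoid of vector bundles on $V$. Suppose that $V$ is smooth and projective, with an ample bundle $\OO(1)$. Fix a sequence $m_1,m_2,\dots$ in which every integer occurs infinitely often. On schemes over $V$, let $\Vect_\infty$ be the colimit of
\[\Vect\xrightarrow{\ \oplus\OO(m_1)\ }\Vect\xrightarrow{\ \oplus\OO(m_2)\ }\cdots.\]
It maps to $\Omega^\infty K$: a bundle $\E$ at stage $k$ goes to $[\E]-\sum_{i\leq k}[\OO(m_i)]$.

\begin{lemma}\label{gc}
The fibres of $\Sing\Vect_\infty(V)\to\Sing\Omega^\infty K(V)$ have the homology of a point.
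\end{lemma}

\begin{proof}
Let $\mathcal S_q$ be the groupoid of flags of subbundles $\E_1\subset\dots\subset\E_q$, so that $\Omega^\infty K=\Omega|\mathcal S_\bullet|$ by Waldhausen's construction. Direct sums give a map $\Vect^q\to\mathcal S_q$, and taking graded pieces is a left inverse. To a flag attach the Rees bundle
\[\sum_{i=1}^q\E_i\boxtimes\OO_{\PP^1}(-i[0])\ \subset\ \E_q\boxtimes\OO_{\PP^1},\]
with the flag given by the partial sums. Its fibre at $1$ is the original flag, and its fibre at $0$ is the associated split flag. Therefore $\Sing\Vect^q\to\Sing\mathcal S_q$ is an equivalence for every $q$.

It follows that the classifying space of the monoid $\Sing\Vect(V)$ is $\Sing|\mathcal S_\bullet|(V)$. Loops commute with the realization of a simplicial object in connected spaces. Hence $\Sing\Omega^\infty K(V)$ is the group completion of $\Sing\Vect(V)$.

Every bundle $\E$ on $V$ is a quotient of some $\OO(m)^{\oplus N}$, with a kernel $\E'$. By the above, $\E\oplus\E'$ and $\OO(m)^{\oplus N}$ lie in the same component of $\Sing\Vect(V)$. So inverting the $\OO(m_i)$ inverts all components. Now apply the group completion theorem \cite{MS,RW}: for a homotopy commutative monoid, the map from such a telescope to the group completion is acyclic.
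\end{proof}

\subsection{The enlarged arrangement}
In the next statement, a morphism of motives and its tensor product with $C(P)$ are denoted by the same symbol.

\begin{proposition}\label{key}
Let $\Y$ be an arrangement in $Z$, and let $P$ be smooth and projective. Let $\OO_Z(1)$ and $\OO_P(1)$ be very ample, with classes $h$ and $h_P$. Let $a\in\CH^n(\Y\times P)$, $n\geq1$. Then there exist an arrangement $\Y'$ in some $Z'$, a very ample bundle $\OO_{Z'}(1)$ with class $h'$, morphisms
\[C(\Y)\xrightarrow{\ \pi^*\ }C(\Y')\xrightarrow{\ \res\ }C^\circ\xrightarrow{\ \rho\ }C(\Y),\]
and finitely many bundles $\E^{(\nu)}$ of constant rank on $\Y'\times P$, such that:
\begin{enumerate}
\item $\pi^*$ and $\res$ are morphisms of commutative algebras, and $\rho\circ\res\circ\pi^*=1$;
\item $\pi^*a$ is a $\Q$-linear combination of the classes $\ch_n(\E^{(\nu)})$;
\item $\res h'=\res\pi^*h$, and each $\res\ch(\E^{(\nu)})$ is the image under $\res\circ\pi^*$ of a polynomial in $a,h,h_P$ with rational coefficients;
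\item for large $m$, the bundles $\E^{(\nu)}\otimes(\OO_{Z'}(m)\boxtimes\OO_P(m))$ are generated by finitely many sections on $\Y'\times P$;
\item if $n\geq2$, the bundles $\det\E^{(\nu)}$ are trivial;
\item every member of $\Y'$ is a product of a member of $\Y$ with projective spaces.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: a finite diagram of bundles.}
By \eqref{chern}, after multiplying $a$ by a positive integer we have $a=\ch(\xi)$, where $\xi$ is a section of the presheaf $W\mapsto\Omega^\infty K(W\times P)$ on $\Y$. Define $\Vect_\infty$ using $\OO_Z(1)\boxtimes\OO_P(1)$. Let $\Phi_p(W)$ be the fibre over $\xi$ of the map
\[\Vect_\infty(W\times P\times T^p)\longrightarrow\Sing\Omega^\infty K(W\times P).\]
Colimits of spaces are stable under pullback. So Lemma \ref{gc} shows that $|\Phi_\bullet(W)|$ has the homology of a point for every $W$.

Let $\Sigma$ be the poset of nonempty finite subsets of $\{0,1,2,\dots\}$. The functor $\Sigma^{op}\to\Delta^{op}$ is cofinal. Indeed, the category of order-preserving maps $\sigma\to[q]$, $\sigma\in\Sigma$, is the face poset of a simplicial complex in which every finite subcomplex lies in a cone, with vertex $(k,q)$ for $k$ large. We may therefore compute realizations over $\Sigma$, and regard $\Phi$ as a presheaf on $\Y\times\Sigma$.

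Every presheaf is a colimit of representable presheaves, and the colimit can be indexed by a poset \cite[4.2.3.15]{Lu}. Write $\Phi$ in this way, with index poset $J_\infty$ and order-preserving map $j\mapsto(W_j,\sigma_j)$. For a subposet $J$, let $N_J(W)$ be the nerve of $\{j\in J: W\subset W_j\}$. Then $|\Phi_\bullet|=N_{J_\infty}$. Taking rational chains, we obtain
\[\operatorname*{colim}_{J\text{ finite}}\Q[N_J]\ \simeq\ \Q\]
as presheaves of complexes on $\Y$. Since $\Y$ is a finite poset, $\Hom(\Q,-)$ commutes with filtered colimits. We can thus fix a finite $J$ such that
\begin{equation}\label{section}
\Q[N_J]\longrightarrow\Q\quad\text{has a section.}
\end{equation}

Choose $s$ such that all $\sigma_j$, $j\in J$, lie in $\{0,\dots,s\}$. For a nonempty subset $\sigma$ of this set, let $T^\sigma\subset T^s$ be the corresponding face, defined by $t_i=t_{i+1}$ for $i\notin\sigma$. Put $\A^\sigma=T^\sigma\cap\A^s$. The faces form an arrangement, because $0$ and $1$ are disjoint sections of $\PP^1$. Put $V_j=W_j\times T^{\sigma_j}$.

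As $J$ is finite, the tautological section of $\Phi$ over $J$ involves only a finite stage of $\Vect_\infty$. It gives compatible bundles $\E_j$ on $V_j\times P$ and a sum $\F=\bigoplus_{i\leq k}\OO(m_i)$. It also identifies $[\E_j]-[\F]$ with $\xi$ in $\Sing\Omega^\infty K(W_j\times P)$, coherently in $j$. Restrict from $T^\bullet$ to $\A^\bullet$ and use the homotopy invariance of $K$-theory. We get
\begin{equation}\label{affine}
\big([\E_j]-[\F]\big)_j=\xi\quad\text{in}\quad\pi_0\lim_{j\in J}K(W_j\times\A^{\sigma_j}\times P).
\end{equation}
In particular all $\E_j$ have the rank of $\F$, since $n\geq1$.

\textbf{Step 2: the arrangement.}
Let $\PP^J$ be the projective space with homogeneous coordinates $x_j$, $j\in J$. For a nonempty chain $\tau\subset J$, let $\PP^\tau$ be the subspace where $x_j=0$ for $j\notin\tau$. Let $\Delta^\tau\subset\PP^\tau$ be the affine space where $\sum x_j$ is invertible. Put $Z'=Z\times T^s\times\PP^J$, and let $\OO_{Z'}(1)$ be the exterior product of the bundles $\OO(1)$ on $Z$, on each factor $\PP^1$, and on $\PP^J$. Define
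\[\Y'=\{\,W\times T^\sigma\times\PP^\tau\ :\ W\in\Y,\ \ W\subset W_{\min\tau},\ \ \emptyset\neq\sigma\subset\sigma_{\min\tau}\,\}.\]
The conditions are preserved when $W$, $\sigma$ or $\tau$ is made smaller. Hence $\Y'$ is an arrangement, and (6) holds.

Let $\pi^*$ be induced by the projections to $W$. Let $\res$ be the restriction to
\[C^\circ=\lim_{\Y'}C(W\times\A^\sigma\times\Delta^\tau)=\lim_{\Y'}C(W).\]
The bundles $\OO(1)$ are trivial on $\A^s$ and $\Delta^J$, so $\res h'=\res\pi^*h$.

For $U\in\Y$, let $N'(U)$ be the nerve of the poset of members $(W,\sigma,\tau)$ of $\Y'$ with $U\subset W$. We claim that $(W,\sigma,\tau)\mapsto\max\tau$ gives an equivalence $N'\to N_J$. It factors through the barycentric subdivision of $N_J(U)$, by $(W,\sigma,\tau)\mapsto\tau$. Fix a chain $\tau_0$ in this subdivision. The subposet where $\tau\supset\tau_0$ deformation retracts to the subposet where $\tau=\tau_0$, which has a greatest element. Quillen's Theorem A proves the claim.

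The morphism $\res\circ\pi^*$ is obtained by mapping $\Q[N']\to\Q$ into the presheaf $W\mapsto C(W)$. Hence \eqref{section} provides its retraction $\rho$. This proves (1).

\textbf{Step 3: the bundles and their sections.}
A compatible family $(\E_j)$ on the $V_j\times P$ defines a bundle $\E$ on $\Y'\times P$: on $W\times T^\sigma\times\PP^\tau\times P$, take the pullback of $\E_{\max\tau}$. This is canonically the pullback of $\E_j$ for every $j\in\tau$.

Every bundle of this form satisfies (4). Indeed, for large $m$ choose generating sections $e_{j,l}$ of $\E_j(m)$ on $V_j\times P$. The product $x_j^me_{j,l}$, taken to be zero when $j\notin\tau$, is a section of $\E(m)$ on $\Y'\times P$. These sections generate, because at each point of $\PP^\tau$ some $x_j$ with $j\in\tau$ is nonzero.

For the bundles of Step 1, equation \eqref{affine} gives
\begin{equation}\label{core}
\res\big(\ch(\E)-\ch(\F)\big)=\res\pi^*a.
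\end{equation}
If $n\geq2$, then $\res c_1(\E)=\res c_1(\F)$. In this case replace $\E$ by $\E\oplus(\det\E)^{-1}$ and $\F$ by $\F\oplus(\det\F)^{-1}$. Equation \eqref{core} still holds, and the determinants are now trivial.

\textbf{Step 4: removing the classes at infinity.}
It remains to turn \eqref{core} into an identity on $\Y'\times P$ itself. Let $\varphi$ be the endomorphism $t_i\mapsto t_i^2$ of $T^s$. It preserves every $T^\sigma$ and every $\A^\sigma$. Put
\[C^1=\lim_{\Y'}C(W\times T^\sigma)=C^\circ\oplus C^+,\]
where $C^\circ$ is included by the projections to $W$, and $C^+$ is the fibre of the restriction to the affine parts. The endomorphism $\varphi^*$ preserves both summands and is the identity on $C^\circ$.

On $C(\PP^1)=\Q\oplus\LL$, squaring acts by $1$ and $2$. So $\prod_{k=1}^s(\varphi^*-2^k)$ is zero on each term of the diagram whose limit is $C^+$. A limit over a finite poset has a finite filtration whose graded pieces are sums of shifts of the terms. Hence this operator is nilpotent on $C^+$. We conclude that there is a polynomial $\sum_kc_kx^k\in\Q[x]$ such that $\sum_kc_k(\varphi^*)^k$ is the projector of $C^1$ onto $C^\circ$.

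The bundle $\E$ is pulled back from the factors $W\times T^\sigma\times P$, so $\ch(\E)$ comes from $C^1\otimes C(P)$. Therefore \eqref{core} gives
\[\sum_kc_k\ch_n\big((\varphi^k)^*\E\big)-\ch_n(\F)=\pi^*a\quad\text{in }\CH^n(\Y'\times P).\]
Take for the $\E^{(\nu)}$ the bundles $(\varphi^k)^*\E$ which occur here, together with $\F$. This proves (2). They are all of the form considered in Step 3, so (4) and (5) hold. Finally (3) follows from \eqref{core}, since $\res\circ\varphi^*=\res$ and $\ch(\F)$ is a polynomial in $h$ and $h_P$.
\end{proof}

\section{Models of mixed Tate motives}

We first attach one layer of Tate objects.

\begin{proposition}\label{tatestep}
Let $M_0$ be Tate realizable, let $n\geq1$, and let
\[\alpha:(\LL^n)^{\oplus k}\longrightarrow M_0[-1]\]
be any morphism. Then $\fib(\alpha)$ is Tate realizable.
\end{proposition}

\begin{proof}
Put $M=M_0[-1]$ and choose $\Y,h,\iota,r$ as in Lemma \ref{normal}. The components of $\iota\alpha$ are classes $a_1,\dots,a_k\in\CH^n(\Y)$, and all products $a_ia_j$ vanish. Together they form a class on $\Y\times P$, where $P$ is the disjoint union of $k$ copies of $\Spec\OO$. Apply Proposition \ref{key} to this class, with $\OO_P(1)$ trivial. A bundle on $\Y'\times P$ is just a $k$-tuple of bundles on $\Y'$. Put
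\[\iota'=\pi^*\iota,\qquad r'=r\circ\rho\circ\res.\]
Then $r'\iota'=1$.

Embed $Z'$ by $\OO_{Z'}(1)$ in a projective space $\PP'$ of larger dimension. By Proposition \ref{key}(4), suitable twists of our bundles define a morphism from $\Y'$ to a product $\Gamma$ of Grassmannians. We get a morphism
\[f:\Y'\longrightarrow G=\PP'\times\Gamma\]
of the form \eqref{graph}, with nowhere dense image. By Proposition \ref{blowup}, the fibre of $f^*:C(G)\to C(\Y')$ is the motive of a Tate pair. It suffices to verify the hypotheses of Lemma \ref{retract} for $\alpha$ and $f^*$.

The class $h'$ and the Chern characters of the twisted bundles are pulled back from $G$. Hence so are the Chern characters of the bundles themselves. By Proposition \ref{key}(2), there are classes $\gamma_j\in\CH^n(G)$ with $f^*\gamma_j=\pi^*a_j$. They define a morphism $i:(\LL^n)^{\oplus k}\to C(G)$ with $f^*i=\iota'\alpha$.

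The motive $C(G)$ is a direct sum of powers of $\LL$, each included by a polynomial $\beta$ in the Chern classes of the tautological bundles. By Proposition \ref{key}(1) and (3), the class $\rho\res f^*\beta$ is a polynomial in $h,a_1,\dots,a_k$. We can write it as
\[\lambda_0+\sum_j\lambda_ja_j+h\beta',\qquad\lambda_j\in\Q.\]
By Lemma \ref{normal}, $r$ kills the first and the last term. It sends $a_j$ to the $j$-th component of $\alpha$. Thus $r'f^*$ factors through $\alpha$ on each summand of $C(G)$, and Lemma \ref{retract} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\OO=\OO_{F,S}$. We first recall why $M$ extends to $\DM(\OO)$. By Borel's computation of the $K$-groups of $\OO$, the iterated extensions of the $\Q(m)$ in $\DM(\OO)$ form an abelian category $\mathcal M$ with a weight filtration, and $\Hom(\Q,\Q(m)[2])=0$ for all $m$; see \cite{Le1,Sch}. The generic fibre functor $\mathcal M\to\MT(F)$ is exact and injective on the groups $\Ext^1(\Q,\Q(m))$. So it is fully faithful, with image closed under subquotients, and it lands in $\MT(\OO_{F,S})$. As a functor to this subcategory it is bijective on these $\Ext^1$ groups, by \eqref{ext}. Since $\Ext^2$ vanishes in $\mathcal M$, it is an equivalence. We may thus regard $M$ as an object of $\DM(\OO)$.

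We show by induction on $n$ that $M[-2n]$ is Tate realizable. For $n=0$, $M$ is the motive of a finite union of copies of $\Spec\OO$. For $n\geq1$, put $M_0=(W_{2n-2}M)[-2n+2]$, which is Tate realizable by induction. Shifting the triangle
\[W_{2n-2}M\longrightarrow M\longrightarrow\Q(-n)^{\oplus k}\longrightarrow(W_{2n-2}M)[1]\]
by $-2n$, we see that $M[-2n]$ is the fibre of a morphism $(\LL^n)^{\oplus k}\to M_0[-1]$. By Proposition \ref{tatestep}, it is a direct summand of $C(X,B)$ for a Tate pair. Pass to the generic fibre and take cohomology in degree $2n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nos}]
Assume (1). Then $M$ belongs to $\MT(\OO_{F,S})$ by \cite[Proposition 1.7]{DG}, and Theorem \ref{main} applied to a twist of $M$ gives (2). Conversely, for a good pair the $\ell$-adic cohomology sheaves of $X$ and of the $B_I$ are lisse over $\OO_{F,S}[1/\ell]$, by smooth and proper base change. Hence so are those of the pair, and (2) implies (1).

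Multiplying the components of $X$ by projective spaces, we may assume in (2) and (3) that $X$ has pure relative dimension $d$. Then $H^q(X_F,B_F)$ is dual to $H^{2d-q}(X_F-B_F)(d)$. So (3) for $M$ is equivalent to (2) for the dual of $M$. Condition (1) is invariant under duality.
\end{proof}

\begin{remark}
For example, the dilogarithm at $i=\sqrt{-1}$ defines an extension of $\Q(-2)$ by $\Q(0)$ over $\Q(i)$. Its period
\[Li_2(i)=-\frac{\pi^2}{48}+i\sum_{k\geq0}\frac{(-1)^k}{(2k+1)^2}\]
involves Catalan's constant. The usual construction on $\PP^1-\{0,1,\infty\}$ degenerates at the prime $1+i$, where the point $i$ meets $1$. The motive is nevertheless unramified everywhere. By Theorem \ref{main}, it is a direct summand of $H^4$ of a Tate pair over $\Z[i]$. The same holds, in degree $2n$, for the extension attached to any element of $K_{2n-1}(\OO_F)$.
\end{remark}

\section{Models of smooth motives}

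We now replace the source $(\LL^n)^{\oplus k}$ by the motive of an arbitrary smooth projective scheme $P$. A morphism out of $C(P)$ involves a pushforward along $P$. We will realize this pushforward by the exceptional divisor of a blowup. In formulas, the letter $x$ stands for the argument of a morphism, and powers of $\LL$ which are clear from the degrees are omitted.

\begin{proposition}\label{smoothstep}
Let $M$ be realizable, let $P$ be smooth and projective of pure relative dimension $d$, and let $\alpha:C(P)\otimes\LL^c\to M$ be any morphism, $c\in\Z$. Then $\fib(\alpha)\otimes\LL^N$ is realizable for some $N$.
\end{proposition}

\begin{proof}
After tensoring with a positive power of $\LL$, we may assume that $c\geq2$ and that $M$ comes with $\Y,h,\iota,r$ as in Lemma \ref{normal}. By duality there is a class $a\in\CH^n(\Y\times P)$, $n=c+d$, such that
\[\iota\alpha(x)=\int_Pa\,x,\]
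where $\int_P$ is the pushforward along $P$. As $a$ factors through $M\otimes C(P)$, we have $a^2=0$. Apply Proposition \ref{key} to $a$. As before, put $r'=r\circ\rho\circ\res$ and embed $Z'$ by $\OO_{Z'}(1)$ in a projective space $\PP'$ of larger dimension.

Choose $k$ with $h_P^{k+1}=0$. Put $Q=P\times\PP^k$, let $t$ be the hyperplane class of $\PP^k$, and put
\[g=h_P+t,\qquad w=\sum_{l=0}^k(-h_P)^l\,t^{k-l}.\]
Then
\begin{equation}\label{w}
g\,w=0,\qquad\int_{\PP^k}w=1.
\end{equation}
Embed $Q$ in some $\PP^N$, with codimension $e\geq1$, by the very ample bundle $\OO_Q(1)$ of class $g$. Let $R$ be the blowup of $\PP^N$ along $Q$, and let $j:E\to R$ be its exceptional divisor. Write $H$ for the hyperplane class of $\PP^N$ and for its pullback to $R$.

\textbf{Step 1: the ambient scheme.}
Pull the bundles $\E^{(\nu)}$ back to $\Y'\times Q$ and twist them by $\OO_{Z'}(m)\boxtimes\OO_Q(m)$, with $m$ large. They define a morphism
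\[u:\Y'\times Q\longrightarrow\Gamma\]
to a product of Grassmannians. Embed $\Gamma$ in $\PP^b$ by a high power of the product of the Pl\"ucker bundles. Since the $\det\E^{(\nu)}$ are trivial, $u^*\OO(1)=\OO_{Z'}(m')\boxtimes\OO_Q(m')$, where $m'$ is as large as we please.

For large $m'$, the module $H^0(Q,\OO(m'))$ is projective over $\OO$ and is a quotient of $H^0(\PP^N,\OO(m'))$, and the twisted ideal sheaf $\mathcal I_Q(m')$ is globally generated. The $b+1$ sections defining $u$ belong to
\[H^0(\Y',\OO(m'))\otimes_\OO H^0(Q,\OO(m')),\]
so they extend to $\Y'\times\PP^N$. Add to them the products of generating sections of $\OO_{Z'}(m')$ with generating sections of $\mathcal I_Q(m')$. The resulting sections have no common zero. They define a morphism
\[\bar u:\Y'\times\PP^N\longrightarrow\PP^{b'}\]
whose restriction to $\Y'\times Q$ is $u$ followed by $\Gamma\subset\PP^b\subset\PP^{b'}$.

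Let $G_0$ be the blowup of $\PP^{b'}\times\PP^N$ along $\Gamma\times Q$. Put $G=\PP'\times G_0$, and let $j_G:E_G\to G$ be the exceptional divisor. For $W'\in\Y'$ we have a closed immersion
\[W'\times\PP^N\longrightarrow\PP'\times\PP^{b'}\times\PP^N,\]
under which the scheme-theoretic inverse image of $\PP'\times\Gamma\times Q$ is $W'\times Q$. Passing to blowups gives a morphism
\[f:\Y'\times R\longrightarrow G\]
of the form \eqref{graph}, with nowhere dense image. By Proposition \ref{blowup}, $\fib(f^*)$ is realizable.

The morphism $f$ pulls the divisor $E_G$ back to $\Y'\times E$. The Gysin map of a divisor is the cup product with its first Chern class with supports. Hence $f^*j_{G*}=j_*f^*$. We write $\zeta$ for the first Chern class of the conormal bundle, both on $E_G$ and on $E$.

Define $\iota'':M\otimes\LL^N\to C(\Y'\times R)$ and its retraction $r''$ by
\[\iota''(x)=\pi^*\iota(x)\,H^N,\qquad r''=r'\circ\int_R.\]
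It remains to verify the hypotheses of Lemma \ref{retract} for $\alpha\otimes\LL^N$ and $f^*$.

\textbf{Step 2: the inclusion.}
By Proposition \ref{key}(2), the pullback of $\pi^*a$ to $\Y'\times Q$ comes from a class $\gamma\in\CH^n(\PP'\times\Gamma\times Q)$. Let $\mathcal N$ be the normal bundle of $Q$ in $\PP^N$, and put
\[\kappa=\sum_{l=0}^{e-1}c_l(\mathcal N)\,\zeta^{e-1-l}.\]
This class is defined on $E_G$. On $E$ it is the top Chern class of the excess bundle. Define
\[i:C(P)\otimes\LL^{c+N}\longrightarrow C(G),\qquad i(x)=j_{G*}(\gamma\,\kappa\,w\,x).\]
Then $f^*i(x)=j_*(\kappa\cdot\pi^*a\cdot w\,x)$. By the excess intersection formula, this is the pullback to $\Y'\times R$ of the pushforward of $\pi^*a\cdot w\,x$ along $Q\subset\PP^N$. Expanding in powers of $H$ and using \eqref{w}, we find
\[f^*i(x)=\sum_{l=0}^N\Big(\int_Q\pi^*a\cdot w\,x\,g^l\Big)H^{N-l}=\Big(\int_P\pi^*a\cdot x\Big)H^N=\iota''\alpha(x).\]

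\textbf{Step 3: the projection.}
By the blowup formula, $C(G)$ is a direct sum of pieces of two kinds. The pieces of the first kind are powers of $\LL$, included by monomials in the hyperplane classes of $\PP'$, $\PP^{b'}$ and $\PP^N$. Such a monomial pulls back to a polynomial in $h'$ and $H$. Its integral over $R$ is a polynomial in $h'$, which $r'$ kills by Lemma \ref{normal}(2) and (3).

The pieces of the second kind are twists of $C(Q)$, included by
\[x\mapsto j_{G*}(\beta\,\zeta^l\,x),\]
where $\beta$ is a polynomial in the Chern classes of the tautological bundles on $\PP'\times\Gamma$. Applying $f^*$ and integrating over $R$ gives $\int_Q\beta'\,s_l\,x$. Here $\beta'$ is the pullback of $\beta$ to $\Y'\times Q$, and $s_l\in\CH^*(Q)$ is the pushforward of $\zeta^l$ from $E$. By Proposition \ref{key}(1) and (3), and because $a^2=0$, we can write
\[\rho\res\beta'=\beta_0+\beta_1a+h\beta_2,\qquad\beta_0,\beta_1\in\CH^*(Q).\]
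The morphism $\rho\circ\res$ acts only on the factor $C(\Y')$. So it commutes with $\int_Q$ and with multiplication by $C(Q)$. The contribution of $\beta_0$ factors through the unit of $C(\Y)$, and that of $h\beta_2$ factors through multiplication by $h$. Both are killed by $r$. Hence on this piece $r''f^*$ is the morphism
\[x\mapsto\alpha\Big(\int_{\PP^k}\beta_1\,s_l\,x\Big).\]

Thus $r''f^*$ factors through $\alpha\otimes\LL^N$. By Lemma \ref{retract}, $\fib(\alpha)\otimes\LL^N$ is a direct summand of the realizable object $\fib(f^*)\oplus(C(P)\otimes\LL^{c+N})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
The motive of a good pair is built by finitely many fibres from $C(X)$ and the $C(B_I)$. This proves one implication.

For the other we use the standard reordering argument from the theory of weight structures \cite{Bo}. Let $\B$ be the class of finite direct sums of objects $C(P)\otimes\LL^c$, with $P$ smooth and projective and $c\in\Z$. Regular schemes have no negative $K$-groups. So (b) and (c) give
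\[\Hom(A,A'[l])=0\qquad\text{for }A,A'\in\B,\ l>0.\]
For classes $\mathcal C,\mathcal C'$, let $\mathcal C*\mathcal C'$ denote the class of extensions of an object of $\mathcal C'$ by an object of $\mathcal C$. This operation is associative. The vanishing shows that every extension in $\B[l]*\B[l']$ with $l\geq l'$ splits, so such factors can be interchanged or merged. Hence, up to a shift, every object of the triangulated category generated by $\B$ lies in
\[\B[-q]*\dots*\B[-1]*\B\]
for some $q\geq0$. Every object of the thick subcategory is a direct summand of an object of this triangulated category. It therefore suffices to show that, for each $M$ in the displayed class, some $M\otimes\LL^N$ is realizable.

We use induction on $q$. Each object of $\B$ is a direct summand of a single $C(P)\otimes\LL^c$ with $P$ of pure relative dimension: take a disjoint union of products with suitable projective spaces. This settles the case $q=0$. For $q\geq1$ we have $M=\fib(A\to M')$, where $A\in\B$ and $M'\in\B[-q+1]*\dots*\B$. By induction, after tensoring with a power of $\LL$ we may assume that $M'$ is realizable. Write $A$ as a summand of some $C(P)\otimes\LL^c$, and extend the morphism $A\to M'$ by zero. The fibre of the extended morphism contains $M$ as a direct summand, and Proposition \ref{smoothstep} completes the proof.
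\end{proof}

\end{document}
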